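\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Om}{\Omega}
\newcommand{\bom}{\overline{\Omega}}
\newcommand{\eps}{\epsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}

\begin{document}

\title[Global regularity for non-convex targets]
{Global regularity in optimal transport and the Monge-Amp\`ere obstacle problem for non-convex targets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, in every dimension, the optimal map from a finite union of convex bodies onto a convex domain is globally $C^{1-\eps}$ and $W^{1,p}$ for all $\eps>0$ and $p<\infty$. The same estimates hold in the Monge-Amp\`ere obstacle problem. The bodies may be disjoint, touch or overlap, so every non-convex polyhedron is allowed, and the densities may have jumps of any size across the faces of a mesh. Previously these estimates were known for continuous densities on convex domains and their small perturbations. It follows that the potential of the inverse map, which is discontinuous in general, is the maximum of finitely many $C^{1,1-\eps}$ functions, with no exceptional set. The estimates fail for $\eps=0$, and also for smooth non-convex domains.
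\end{abstract}

\maketitle

\section{Introduction}

This paper concerns convex solutions $u:\R^n\to\R$, $n\ge2$, of the optimal transport equation
\begin{equation}\label{ot}
(Du)_\sharp f=g
\end{equation}
and of the Monge-Amp\`ere obstacle problem
\begin{equation}\label{mao}
(Du)_\sharp (f\chi_U)=g,\qquad U:=\{u>\tfrac12|x|^2\}.
\end{equation}
Here $f,g\ge0$ are bounded and compactly supported, and $T_\sharp f=g$ means that $\int\varphi(T)f=\int\varphi g$ for all bounded continuous $\varphi$. Equation \eqref{mao} describes the optimal partial transport that fills $g$ with a part of $f$. The set $U$ is the active region, and its boundary is the free boundary. In \eqref{mao} we always replace $u$ by $\max\{u,\frac12|x|^2\}$. We write $\Om,\Om^*$ for the interiors of the supports of $f,g$.

For convex $\Om,\Om^*$, the global theory of \eqref{ot} began with Caffarelli \cite{C92b,C96}. For continuous densities, Chen, Liu and X.-J. Wang \cite{CLW1} proved the global $C^{1,1-\eps}$ and $W^{2,p}$ estimates on $C^{1,1}$ convex domains. The boundary smoothness was removed by Savin and Yu \cite{SY} for constant densities in the plane, by Collins and Tong \cite{CT} for Dini densities in all dimensions, and by Chen, Li and X. Wang \cite{CLiW} for continuous densities. The obstacle problem was introduced by Caffarelli and McCann \cite{CM}; see also \cite{Fi,CLWf}. Chen, Liu and X. Wang \cite{CLW} showed that for $C^2$ uniformly convex domains the active region is Lipschitz and the global $W^{2,p}$ estimate holds. They proposed a target with two convex components as the next case.

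Once $\Om^*$ is not convex, $Du$ is in general discontinuous \cite{C92}. One then asks whether $u$ is piecewise regular, and whether the estimates of the convex theory survive for the dual potential
\begin{equation}\label{defv}
v(y):=\sup_{x\in\Om}\{x\cdot y-u(x)\},\qquad y\in\R^n .
\end{equation}
Figalli and Kim \cite{FK} proved regularity outside a closed null set. The interfaces caused by separated convex components were studied in \cite{KM,CL}, and polygonal targets in \cite{CLL}. Global Sobolev estimates are known for small perturbations of convex domains \cite{CLW2}. They are also known, with a limited exponent, for certain planar domains, by Mooney and Rakshit \cite{MR} and by Hu and Li \cite{HL}.

The closest work is by Chen, Li, Li, Liu and Wu \cite{CLLLW}. For polyhedral targets they showed that the singular set and the free boundary are smooth off a set of dimension $n-2$. Their proof uses a pointwise $C^{1,1-\eps}$ estimate of $v$ at the extreme points of $\partial u(x)$, for interior points $x$ with $\dim\partial u(x)\le1$. Its constants depend on the point, and it does not cover junctions or the fixed boundary.

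Here we prove the full global estimates for the following class of data.

\begin{definition}
A \emph{convex body} is a compact convex set with non-empty interior. A density is \emph{admissible} if it equals a.e.\ a finite sum $\sum_b g_b\chi_{G_b}$, where each $g_b$ is continuous and positive on $\R^n$, and each $G_b$ is a finite union of convex bodies.
\end{definition}

A positive continuous density on any polyhedron, or on any finite union of balls, is admissible. So is a density that is positive and continuous on each closed cell of a finite simplicial mesh, with arbitrary jumps between the cells.

\begin{theorem}\label{main1}
Let $f,g$ be admissible and let $\Om$ be convex. Let $u$ be a convex solution of \eqref{ot}, or of \eqref{mao} with $\bom\cap\overline{\Om^*}=\emptyset$. Then
$$Dv\in C^{1-\eps}(\R^n)\quad\text{and}\quad v\in W^{2,p}(\Om^*)\qquad\text{for all }\eps\in(0,1),\ p\in(1,\infty).$$
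\end{theorem}

No smoothness, strict convexity, connectedness or transversality is required of the bodies. In contrast with linear elliptic problems, re-entrant corners do not restrict $p$. The next theorem describes $u$ itself.

\begin{theorem}\label{main2}
Under the hypotheses of Theorem \ref{main1}, write $\overline{\Om^*}=Y_1\cup\dots\cup Y_N$ with convex bodies $Y_j$. Let $u_j(x):=\max_{y\in Y_j}\{x\cdot y-v(y)\}$, and in the case of \eqref{mao} add $u_0:=\frac12|x|^2$ to this list. The following hold for all $\eps\in(0,1)$ and $p<\infty$.
\begin{itemize}
\item[$(i)$] $u=\max_j u_j$ on $\bom$, and each $u_j$ is $C^{1,1-\eps}$. In $\Om$, the discontinuity set of $Du$ and the free boundary lie in the finitely many $C^{1,1-\eps}$ hypersurfaces $\{u_j=u_l,\ Du_j\ne Du_l\}$.
\item[$(ii)$] $Du\in SBV(\Om)$, and the absolutely continuous part of $D^2u$ is in $L^p(\Om)$.
\item[$(iii)$] If the $Y_j$ are disjoint, each cell $U_j:=\Om\cap\{u_j>u_l\ \forall\,l\ne j\}$, $j\ge1$, is a Lipschitz domain. The map $Du_j:\overline{U_j}\to Y_j$ is a homeomorphism, and both it and its inverse are $C^{1-\eps}$ and $W^{1,p}$.
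\end{itemize}
\end{theorem}

The main results of \cite{CLW} correspond to $N=1$ with $C^2$ uniformly convex domains. For interior estimates the shape of the source plays no role.

\begin{theorem}\label{main3}
Let $g$ be admissible. Assume that near a point $\bar x$ the density $f$ is positive and agrees with an admissible density. Let $u$ solve \eqref{ot}, or \eqref{mao} with $\bar x\notin\overline{\Om^*}$, and take the supremum in \eqref{defv} over a closed ball containing the support of $f$. Then $(i)$ and $(ii)$ of Theorem \ref{main2} hold near $\bar x$, using only those $u_j$ with $u_j(\bar x)=u(\bar x)$. Moreover, $v$ is $C^{1,1-\eps}$ and $W^{2,p}$ in $\Om^*\cap\mathcal N$ for a neighbourhood $\mathcal N$ of $\partial u(\bar x)\cap\overline{\Om^*}$.
\end{theorem}

\begin{corollary}\label{cor}
Let $w$ be a strictly convex Alexandrov solution of $\det D^2w=g$ in a domain where the admissible density $g$ is positive. Then $w\in W^{2,p}_{loc}$ for all $p<\infty$, however large the jumps of $g$ are.
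\end{corollary}

\begin{remark}
Theorem \ref{main3} covers the partial transport of any mass $m>0$ between disjoint supports. Let $f_m,g_m$ be the marginals of the optimal plan. By duality \cite{CM}, there are $\lambda>0$ and $\phi,\psi\ge0$ with $\phi(x)+\psi(y)\ge\lambda-\frac12|x-y|^2$ and equality on the plan, such that $\phi=0$ a.e.\ on $\{f_m<f\}$ and $\psi=0$ a.e.\ on $\{g_m<g\}$. We may take $\phi(x)=\sup_y(\lambda-\psi(y)-\frac12|x-y|^2)_+$, which has its maximal value $\lambda$ on $\{\psi=0\}$. Then $u=\phi+\frac12|x|^2$ is convex and solves \eqref{mao} with $f+g-g_m$ in place of $f$. We claim no estimate up to the fixed boundary in this case, nor when both domains are non-convex.
\end{remark}

The proof has two parts. The first is a monotonicity formula modelled on that of Collins and Tong \cite{CT}. Our version involves only first derivatives of the potentials, so it tolerates jumps of the map and $L^1$ errors in the densities. As in \cite{CLiW}, the errors are averaged over scales and need not be summable. As in \cite{CLLLW}, distant parts of the target are discarded because their preimage is thin.

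The formula says nothing at the scales where a body is neither near to the base point nor far from it, and these scales are the obstruction to a uniform estimate. The second part of the proof crosses them. We follow one base point in each body, and show that the one with the largest sub-level set must separate from the others.

The paper is arranged as follows. Section \ref{S2} collects elementary facts on sub-level sets. Section \ref{S3} contains a localisation lemma, and Section \ref{S4} the monotonicity formula. The $C^{1,1-\eps}$ and $W^{2,p}$ estimates are proved in Sections \ref{S5} and \ref{S6}. Section \ref{S7} gives examples on sharpness.

\section{Preliminaries}\label{S2}

\subsection{Potential functions}
We treat the three theorems together. In the \emph{global case} (Theorems \ref{main1} and \ref{main2}), put $X=X_0=\bom$. In the \emph{local case} (Theorem \ref{main3}), $\Om$ denotes from now on a small ball about $\bar x$, $X_0$ is the concentric closed ball of half the radius, and $X$ is the ball used to define $v$. In both cases we fix $\mu\in(0,\frac14]$ with
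\begin{equation}\label{mu}
x_0+2\mu(X-x_0)\subset\bom\qquad\forall\,x_0\in X_0 .
\end{equation}
For \eqref{ot} we set $U=\R^n$.

Write $f=\sum_a f_a\chi_{F_a}$ in $\Om$ and $g=\sum_b g_b\chi_{G_b}$, with at most $N$ terms each. Each $F_a$ is a union of some of the convex bodies $X_1,\dots,X_N$. Each $G_b$ is a union of some of $Y_1,\dots,Y_N$, and $Y:=\bigcup_lY_l=\overline{\Om^*}$. We may assume that $f,g\le\Lambda$, that $\Lambda^{-1}\le f_a,g_b\le\Lambda$, and that the $f_a,g_b$ have a common modulus of continuity $\varpi$.

Constants $c,C$, and those implicit in $\approx$, depend only on the \emph{data}. These are $n,N,\Lambda,\varpi,\mu$, the inradii of the bodies and of $X$, the radius of a ball $B_R(0)$ containing them, and the Lipschitz constant of $u$ on $X$. They include $\dist(\bom,Y)$ for \eqref{mao}, and the radius of $\Om$ in the local case.

Since $Du(x)=x$ a.e.\ outside $U$, every Borel set $E$ satisfies
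\begin{equation}\label{mass}
|E\cap Y|\le C|\{x\in X:Du(x)\in E\}|,\qquad |\{x\in\Om:Du(x)\in E\}|\le C|E| .
\end{equation}

Let
$$\Phi(x,y):=u(x)+v(y)-x\cdot y\ \ge0,\qquad x\in X,\ y\in\R^n .$$
This function is convex in each variable, and $\Phi(x,Du(x))=0$. Write $\Delta_zv(y):=v(y+z)+v(y-z)-2v(y)$. We shall often use the identities
\begin{gather}
\Phi(x,y+z)+\Phi(x,y-z)=2\Phi(x,y)+\Delta_zv(y),\label{I1}\\
\Phi(x+\xi,y)+\Phi(x-\xi,y)=2\Phi(x,y)+\Delta_\xi u(x),\label{I2}\\
\Phi(x,y')+\Phi(x',y)=\Phi(x,y)+\Phi(x',y')+(x-x')\cdot(y-y').\label{I3}
\end{gather}

\subsection{Convex bodies}
Let $W(E,z):=\sup_{x,x'\in E}(x-x')\cdot z$. Let $K$ be a convex body with diameter $d$ and inradius $r$. John's lemma gives
\begin{equation}\label{G1}
c\,d\,r^{n-1}\le|K|\le Cd^{n-1}r,\qquad \min_{|e|=1}W(K,e)\approx r .
\end{equation}
Comparing $K$ with the double cone over its largest section orthogonal to $z$, we get
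\begin{equation}\label{G2}
|E|\le n\frac{W(E,z)}{W(K,z)}|K|\quad\text{for }E\subset K,\qquad\text{hence}\quad |K\cap B_\rho(x)|\le \frac{2n\rho}{d}|K| .
\end{equation}
Every convex subset of $K$ has perimeter at most $\mathcal H^{n-1}(\partial K)\le n|K|/r$. By the coarea formula, for any convex set $A$,
\begin{equation}\label{G3}
|\{x\in K:0<\dist(x,A)\le\delta\}|\le n\delta|K|/r .
\end{equation}

\subsection{Sub-level sets}
For $y\in\R^n$ and $t\ge0$ let
$$K_t(y):=\{x\in X:\Phi(x,y)\le t\},\qquad Z_t[v](y):=\{z\in\R^n:\Delta_zv(y)\le t\}.$$
Both sets are convex, the second is symmetric, and $K_0(y)=\partial v(y)\neq\emptyset$. Let $d_t(y)$ and $r_t(y)$ be the diameter and the inradius of $K_t(y)$. By convexity,
\begin{equation}\label{scale}
x^*+\theta(K_t(y)-x^*)\subset K_{\theta t}(y)\subset K_t(y)\qquad\text{for }x^*\in K_0(y),\ 0<\theta\le1 .
\end{equation}
Thus a bounded factor in $t$ changes $|K_t|,d_t,r_t$ by bounded factors. For $y\in Y$ we have $r_1(y)\approx d_1(y)\approx1$, and so $t/d_t(y)\le C$ for $t\le1$.

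\begin{lemma}\label{dual}
Let $y\in\R^n$ and $t>0$.
\begin{itemize}
\item[$(a)$] If $W(K_t(y),z)\le t$, then $z\in Z_t[v](y)$, and $\Phi(x,y+z)\le\Phi(x,y)+t$ for all $x\in K_t(y)$.
\item[$(b)$] If $z\in Z_t[v](y)$, then $K_t(y)\subset K_{3t}(y+z)$ and $W(K_t(y),z)\le3t$.
\item[$(c)$] If $|K_{3t}(y+z)|\le A|K_t(y)|$ for all $z\in Z_t[v](y)$, then
$$\big(1+\tfrac1{nA}\big)Z_t[v](y)\subset Z_{7t}[v](y).$$
\end{itemize}
In particular, $\diam Z_t[v](y)\approx t/r_t(y)$.
\end{lemma}

\begin{proof}
Fix $x^*\in K_0(y)$.

$(a)$ If $\Phi(x,y)=s>t$, then $x^*+\frac ts(x-x^*)\in K_t(y)$, so $x\cdot z-s\le x^*\cdot z$. Hence
$$v(y+z)-v(y)=\max_{x\in X}\{x\cdot z-\Phi(x,y)\}\le\max_{x\in K_t(y)}x\cdot z .$$
This and the same inequality for $-z$ give both assertions.

$(b)$ The inclusion follows from \eqref{I1}. For $x,x'\in K_t(y)$, \eqref{I3} and \eqref{I1} give
$$(x-x')\cdot z\le\Phi(x',y+z)-\Phi(x',y)+\Phi(x,y)\le3t.$$

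$(c)$ Let $z\in Z_t[v](y)$ and $\theta=1/(nA)$. By $(b)$ and \eqref{G2}, $W(K_{3t}(y\pm z),\theta z)\le3t$. Then $(a)$ gives $\Phi(x^*,y\pm(1+\theta)z)\le\Phi(x^*,y\pm z)+3t$. Adding these two inequalities, we get $\Delta_{(1+\theta)z}v(y)\le7t$.
\end{proof}

We also need the dual objects. For $x\in\R^n$ let
$$u_l(x):=\max_{y\in Y_l}\{x\cdot y-v(y)\},\qquad L^l_t(x):=\{y\in Y_l:u_l(x)+v(y)-x\cdot y\le t\}.$$
Only convexity was used in \eqref{scale} and Lemma \ref{dual}, so they hold with $L^l_t(x)$ and $Z_t[u_l](x)$ in place of $K_t(y)$ and $Z_t[v](y)$. For $x\in X$ put
$$\tau_l(x):=u(x)-u_l(x)=\min_{Y_l}\Phi(x,\cdot)\ge0.$$
Then $L^l_t(x)=\{y\in Y_l:\Phi(x,y)\le\tau_l(x)+t\}$.

\begin{lemma}\label{vol}
Let $0<t\le1$.
\begin{itemize}
\item[$(a)$] If $K_t(y)\subset\bom$, then $|K_t(y)|\le Ct^{n/2}$.
\item[$(b)$] If $x\in\R^n$ and $y\in L^l_t(x)$, then $|L^l_t(x)|\le C|K_t(y)|$.
\item[$(c)$] If $x\in X$, $\tau_l(x)\le t$ and $y\in L_0^l(x)$, then $L^l_t(x)$ contains a ball of radius $ct/d_t(y)$.
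\item[$(d)$] If $y\in Y$, then $d_t(y)^{2n-1}r_t(y)\ge ct^n$.
\end{itemize}
\end{lemma}

\begin{proof}
$(a)$ Let $x'+E$ be the John ellipsoid of $K_t(y)$, with $E$ centred at $0$. On $x'+\frac12E$ we have $Du\in y+2tE^\circ$, where $E^\circ$ is the polar body. By \eqref{mass}, $|E|\le Ct^n/|E|$.

$(b)$ Let $x'\in X$ and $Du(x')=\frac12(y+y')$ with $y'\in L^l_t(x)$. By \eqref{I1},
$$\Phi(x',y)\le v(y)+v(y')-2v\big(\tfrac{y+y'}2\big)\le2t.$$
Now apply \eqref{mass} to the set $\frac12(y+L^l_t(x))\subset Y_l$.

$(c)$ By Lemma \ref{dual}$(a)$, $L^l_t(x)\supset Y_l\cap B_{t/d_t(y)}(y)$. This set contains the required ball, since $Y_l$ is a convex body and $t/d_t(y)\le C$.

$(d)$ Let $y\in Y_l$ and $x\in K_0(y)$. Then $(b)$ and $(c)$ give $|K_t(y)|\ge c(t/d_t(y))^n$, and we use \eqref{G1}.
\end{proof}

\begin{lemma}\label{cover}
Let $y\in\R^n$ and $a\in K_t(y)$, and assume that $a+\mu(X-a)\subset\bom$. Then for a.e.\ $x\in a+\mu(K_t(y)-a)$, either $|x-a|\le2\sqrt t$, or $Du(x)\in L^l_{2t}(a)$ for some $l$ with $\tau_l(a)\le2t$.
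\end{lemma}

\begin{proof}
Both $a$ and $2x-a$ lie in $K_t(y)$, so \eqref{I2} gives $\Phi(a,Du(x))\le\Delta_{x-a}u(x)\le2t$. For a.e.\ $x\in\Om\cap U$ we have $Du(x)\in Y$, and the second alternative follows. For a.e.\ $x\in\Om\setminus U$ we have $Du(x)=x$ and $u(x)=\frac12|x|^2$. Since $u(a)\ge\frac12|a|^2$, this gives $\Phi(a,Du(x))\ge\frac12|x-a|^2$.
\end{proof}

\section{A localisation lemma}\label{S3}

Fix $x_0\in X_0$, and define the non-decreasing function
$$\omega(t):=\sup\big(\{\sqrt t\}\cup\{d_t(y):y\in Y,\ \Phi(x_0,y)\le t\}\big).$$
The next lemma replaces Caffarelli's geometric decay of sections \cite{C92b}. It uses only the bounds on $f$ and $g$. For polyhedral targets, qualitative strict convexity of $u$ was proved in \cite{CLLLW}, where a piece of largest mass is also selected.

\begin{lemma}\label{loc}
There is $\kappa>0$, depending only on the data, such that $\omega(t)\le C(t/H)^\kappa\omega(H)$ for $0<t\le H\le1$.
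\end{lemma}

\begin{proof}
It suffices to find $\theta\in(0,\frac14)$ with $\omega(\theta H)\le\frac12\omega(H)$ for all $H\le1$. Suppose this inequality fails, and put $h=\theta H$. Then there are $y\in Y$ and $x_1$ such that $x_0,x_1\in K_h(y)$ and $|x_1-x_0|\ge\frac14\omega(H)$. Let $\xi=\mu(x_1-x_0)$ and $a=x_0+\xi$. By \eqref{mu} and \eqref{I2},
$$a+\mu(X-a)\subset\bom,\qquad\Delta_\xi u(a)\le2h,\qquad|\xi|\ge c\,\omega(H)\ge c\sqrt H .$$
Choose $y_l\in L_0^l(a)$ for each $l$. If $t\ge h$ and $\tau_l(a)\le t$, then \eqref{I2} and $u_l\le u$ give
\begin{equation}\label{l1}
\Phi(a\pm\xi,y_l)\le4t,\qquad\Delta_\xi u_l(a)\le4t .
\end{equation}
In particular, $d_t(y_l)\ge\frac12|\xi|$ and $\frac14\xi\in Z_t[u_l](a)$.

Let $h\le t\le c_1H$, where $c_1\le\frac17$ is small, and assume that no $\tau_l(a)$ lies in $(t,2t]$. Some index has $\tau_l(a)\le t$, because $\Phi(a,y)\le h$. Among these indices, select one for which $|L^l_t(a)|$ is largest. By Lemma \ref{cover}, \eqref{G2} and \eqref{mass},
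$$\mu^n|K_t(y_l)|\le C\frac{\sqrt t}{|\xi|}|K_t(y_l)|+C|L^l_t(a)| .$$
We fix $c_1$, independently of $\theta$, so that the first term on the right can be absorbed. If $\zeta\in Z_t[u_l](a)$, then $y_l\in L^l_{3t}(a+\zeta)$ by Lemma \ref{dual}$(b)$. So Lemma \ref{vol}$(b)$ yields
$$|L^l_{3t}(a+\zeta)|\le C|K_t(y_l)|\le C|L^l_t(a)|.$$
Hence Lemma \ref{dual}$(c)$ gives
\begin{equation}\label{l2}
(1+c)Z_t[u_l](a)\subset Z_{7t}[u_l](a).
\end{equation}

Apply this to the heights $t=7^ih\le c_1H$, $i\ge0$, of which at most $N$ are excluded. Let $M$ be given. If $\theta$ is small enough, one index $l$ is selected so many times that \eqref{l1} and \eqref{l2} imply $M\xi\in Z_H[u_l](a)$. Then $W(L^l_H(a),\xi)\le3H/M$ by Lemma \ref{dual}$(b)$.

On the other hand, $\Phi(x_0,y_l)\le H$ by \eqref{l1}, so $d_H(y_l)\le\omega(H)$. Lemma \ref{vol}$(c)$ now gives $W(L^l_H(a),\xi)\ge cH|\xi|/\omega(H)\ge cH$. This is a contradiction for large $M$.
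\end{proof}

A bound at one point of $Y_l$ controls the other relevant points of $Y_l$.

\begin{lemma}\label{transfer}
Let $y_l\in L_0^l(x_0)$, $\tau_l(x_0)\le t\le1$ and $M\ge1$. Assume that $d_{t'}(y_l)\le M\sqrt{t'}$ for all $t'\ge t$. Then
$$|x-x_0|\le CM^{2n+1}\sqrt t\qquad\text{for all }y\in L^l_t(x_0),\ x\in K_t(y).$$
\end{lemma}

\begin{proof}
By Lemma \ref{vol}, the set $L^l_t(x_0)$ has inradius at least $c\sqrt t/M$ and volume at most $CM^nt^{n/2}$. Hence $|y-y_l|\le CM^{2n-1}\sqrt t$. By \eqref{I3}, both $x$ and $x_0$ lie in $K_{t'}(y_l)$ for $t'=2t+|x-x_0||y-y_l|$. Thus $|x-x_0|^2\le M^2t'$, and the estimate follows.
\end{proof}

\section{A monotonicity formula}\label{S4}

In this section we fix $y^*\in Y$ and $x^*\in K_0(y^*)$, and write $K_t,d_t,r_t$ for $K_t(y^*),d_t(y^*),r_t(y^*)$. Let $\eta>0$ be small. We call a height $t\le1$ \emph{$\eta$-clean} if
\begin{itemize}
\item $K_t\subset\bom$, $d_t\le\eta$ and $t/r_t\le\eta^2$;
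\item for each $i$, either $\dist(x^*,X_i)\le\eta r_t$ or $\dist(x^*,X_i)>d_t$;
\item for each $l$, either $\dist(y^*,Y_l)\le\eta t/d_t$ or $\dist(y^*,Y_l)>t/(\eta r_t)$.
\end{itemize}
A body is \emph{near} in the first alternative and \emph{far} in the second. Put
$$\mathcal E(t):=1+|\log(\sqrt t/r_t)|,\qquad\hat\eta:=\eta+\varpi(\eta).$$

\begin{proposition}\label{mono}
There is $\eta_0>0$ with the following property. If $\eta\le\eta_0$ and every $t\in[t_1,t_0]$ is $\eta$-clean, then
$$\mathcal E(t_1)\le C\Big(\mathcal E(t_0)+\sqrt{\mathcal E(t_0)\,T}+\sqrt{\hat\eta}\,T\Big),\qquad T:=\log(t_0/t_1).$$
\end{proposition}

\begin{proof}
By continuity, the near bodies are the same for all $t\in[t_1,t_0]$. Replace each far body by the empty set. Replace each near $X_i$ by its closed neighbourhood $\hat X_i$ of radius $\dist(x^*,X_i)$, and each near $Y_l$ by its closed neighbourhood $\hat Y_l$ of radius $\dist(y^*,Y_l)$. This turns $F_a,G_b$ into sets $\hat F_a,\hat G_b$. The functions
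$$\hat f:=\chi_X\sum_af_a(x^*)\chi_{\hat F_a},\qquad\hat g:=\sum_bg_b(y^*)\chi_{\hat G_b}$$
do not depend on $t$. They are non-increasing along rays from $x^*$ and $y^*$, respectively. Define
$$P(x):=\min\{\Phi(x,y^*)/t,1\},\qquad Q(y):=\min\{\Phi(x^*,y)/t,1\},$$
$$I(t):=\int_X(1-P)^2\hat f\,dx+\int_{\R^n}(1-Q)^2\hat g\,dy .$$

\emph{Step 1: the errors.} Fix $t$, and let $R=t/(\eta r_t)\le\eta$ and $S=\{y:\Phi(x^*,y)\le t\}$. Let $\gamma$ be the restriction of the plan $(\mathrm{Id}\times Du)_\sharp(f\chi_U)$ to $\{|y-y^*|<R\}$, and let $\tilde f,\tilde g$ be its marginals. We claim that
\begin{equation}\label{err}
\int_{K_t}\big(|f-\tilde f|+|\hat f-\tilde f|\big)+\int_S|\hat g-\tilde g|\le C\hat\eta|K_t|,\qquad I(t)\approx|K_t| .
\end{equation}
The coarea formula for $\Phi(\cdot,y^*)$ gives $\int_{K_t}|Du-y^*|\le nt|K_t|/r_t$. Hence
\begin{equation}\label{cheb}
|\{x\in K_t:|Du(x)-y^*|\ge R/2\}|\le C\eta|K_t| .
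\end{equation}
For \eqref{mao}, this set contains almost all of $K_t\setminus U$, provided $\eta_0<\dist(\bom,Y)$. This bounds $\int_{K_t}|f-\tilde f|$. The far bodies $X_i$ do not meet $K_t$, and the near ones satisfy $|K_t\cap(\hat X_i\setminus X_i)|\le n\eta|K_t|$ by \eqref{G3}. Since $d_t\le\eta$, we get $\int_{K_t}|\hat f-f|\le C\hat\eta|K_t|$.

For a near body $Y_l$, let $A=S\cap\hat Y_l$ and $A'=\frac12(y^*+A)\subset A$. By Lemma \ref{dual}$(a)$, $S\supset B_{t/d_t}(y^*)$, so $A$ has inradius at least $ct/d_t$. Thus $|A\setminus Y_l|\le C\eta|A|$ by \eqref{G3}. If $x\in X$ and $Du(x)\in A'$, then $x\in K_t$ by \eqref{I1}. Therefore \eqref{mass} gives
$$|E|\le C\eta|A|+C|\{x\in K_t:Du(x)\in E\}|\qquad\text{for }E\subset A'.$$
Taking $E=A'$ yields $|A|\le C|K_t|$. Taking $E=A'\setminus B_{R/2}(y^*)$ and using \eqref{cheb} yields $|A\setminus B_R(y^*)|\le C\eta|K_t|$.

Now $\tilde g=g\chi_{B_R(y^*)}$, and no far body meets $B_R(y^*)$. So in $S$, both $\hat g$ and $\tilde g$ vanish outside the sets $A$. They differ by at most $C\varpi(\eta)$ outside the sets $A\setminus Y_l$ and $A\setminus B_R(y^*)$. This proves the first part of \eqref{err}. The second part follows, because $|A|\le C|K_t|$ and $P\le\frac12$ on $K_{t/2}$.

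\emph{Step 2: monotonicity.} Let $\varphi\ge0$ be Lipschitz on $X$. Integration by parts along rays from $x^*$ gives
\begin{equation}\label{ray}
\int_X\big(n\varphi+(x-x^*)\cdot D\varphi\big)\hat f\,dx\ge0 .
\end{equation}
The same holds with $\chi_X$ in place of $\hat f$, and also on $\R^n$ with $y^*,\hat g$ in place of $x^*,\hat f$. If $\Phi(x,y)=0$, then \eqref{I3} gives
$$(x-x^*)\cdot(y-y^*)=\Phi(x,y^*)+\Phi(x^*,y)\ge t\big(P(x)+Q(y)\big).$$
Hence $\varphi=(1-P)^2$ satisfies, a.e.\ in $X$,
\begin{equation}\label{der}
(x-x^*)\cdot D\varphi\le-2(1-P)\big(P+Q(Du)\big),\qquad t\,\partial_t\varphi=2(1-P)P .
\end{equation}
The symmetric relations hold for $(1-Q)^2$. Using \eqref{ray}, we obtain
$$nI-2tI'\ge2\int_X(1-P)\big(Q(Du)-P\big)\hat f\,dx+2\int_{\R^n}(1-Q)\big(P(Dv)-Q\big)\hat g\,dy .$$
The two integrands are bounded, and they vanish outside $K_t$ and $S$, respectively. By \eqref{err}, we may replace $\hat f,\hat g$ by $\tilde f,\tilde g$ at the cost of $C\hat\eta|K_t|$. Both integrals then become integrals against $\gamma$. Since
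$$(1-P)(Q-P)+(1-Q)(P-Q)=(P-Q)^2,$$
we arrive at the monotonicity formula
\begin{equation}\label{MF}
nI(t)-2tI'(t)\ge2\int\big(P(x)-Q(y)\big)^2d\gamma-C\hat\eta|K_t| .
\end{equation}

Let $\mathcal D(t):=|K_t|^{-1}\int_{K_t}(P-Q(Du))^2dx$. By \eqref{err} and \eqref{MF}, $n-2tI'/I\ge c\mathcal D-C\hat\eta$. Moreover, $I(t_0)\ge cr_{t_0}^n$, and $I(t_1)\le Ct_1^{n/2}$ by Lemma \ref{vol}$(a)$. Integrating, we find
\begin{equation}\label{defect}
\int_{t_1}^{t_0}\mathcal D(t)\,\frac{dt}t\le C\big(\mathcal E(t_0)+\hat\eta T\big).
\end{equation}

\emph{Step 3: the widths.} For a unit vector $e$, let
$$I_e(t):=\int_X(1-P)^2\,|(x-x^*)\cdot e|\,dx .$$
Then $I_e(t)\approx W(K_t,e)|K_t|$, where the lower bound follows from \eqref{G2} applied to $K_{t/2}$. Apply \eqref{ray}, with the weight $\chi_X$, to the integrand of $I_e$. By \eqref{der},
$$(n+1)I_e-2tI_e'\ge-2\int_{K_t}|P-Q(Du)|\,|(x-x^*)\cdot e|\,dx\ge-C\sqrt{\mathcal D}\,I_e .$$
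Therefore
$$t_1^{-\frac{n+1}2}I_e(t_1)\ge t_0^{-\frac{n+1}2}I_e(t_0)\exp\Big(-C\int_{t_1}^{t_0}\sqrt{\mathcal D}\,\frac{dt}t\Big).$$
Choose $e$ with $W(K_{t_1},e)\approx r_{t_1}$. The left side is then at most $Cr_{t_1}/\sqrt{t_1}$, while $I_e(t_0)\ge cr_{t_0}^{n+1}$. Also $r_{t_1}\le C\sqrt{t_1}$. The proposition now follows from \eqref{defect} and the Cauchy--Schwarz inequality.
\end{proof}

\section{$C^{1,1-\eps}$ estimate}\label{S5}

\begin{proposition}\label{round}
For each $\eps\in(0,\frac12)$ there is $C_\eps$, depending only on $\eps$ and the data, with the following property. If $x_0\in X_0$, $y\in Y$ and $\Phi(x_0,y)=0$, then
$$C_\eps^{-1}t^{\frac12+\eps}\le r_t(y)\le d_t(y)\le C_\eps t^{\frac12-\eps}\qquad\text{for }0<t\le1 .$$
\end{proposition}

\begin{proof}
By Lemma \ref{vol}$(d)$, it suffices to prove the upper bound for every $\eps$. If it fails, there is a sequence of problems with the same data, of pairs $(x_0,y)$ and of heights $h\to0$, such that $d_h(y)\ge h^{1/2-\eps}$. We omit the index of the sequence. Choose $y_j\in L_0^j(x_0)$ and $x_j\in K_0(y_j)$ for $j=1,\dots,N$. We may assume that $y_1=y$, so that $\tau_1(x_0)=0$.

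For a bounded sequence $b\ge0$, write $[b]:=\lim\log b/\log h\in[0,\infty]$. After passing to a subsequence, the numbers
$$\sigma_j:=[\tau_j(x_0)],\qquad[\dist(x_j,X_i)],\qquad[\dist(y_j,Y_l)]$$
all exist. We call the last two families the \emph{distance exponents}. By \eqref{scale} and the Arzel\`a--Ascoli theorem, we may also assume that the limits
$$\alpha_j(s):=[d_{h^s}(y_j)],\qquad\beta_j(s):=[r_{h^s}(y_j)]$$
exist uniformly for $s\in[0,1]$. The four functions $\alpha_j$, $\beta_j$, $s-\alpha_j$, $s-\beta_j$ are non-decreasing and $1$-Lipschitz, and they vanish at $0$.

If $0<s<\sigma_j$, then eventually $x_0\in K_{h^s}(y_j)$, and $K_{h^s}(y_j)\subset\bom$ by Lemma \ref{loc}. For such $s$, Lemma \ref{vol}$(a),(d)$ and \eqref{G1} give
\begin{equation}\label{ab}
\alpha_j\le\beta_j,\qquad\alpha_j+(n-1)\beta_j\ge\frac{ns}2,\qquad(2n-1)\alpha_j+\beta_j\le ns .
\end{equation}

Let $s_0$ be the largest number in $[0,1]$ such that
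\begin{equation}\label{ind}
\alpha_j(s)=\beta_j(s)=s/2\qquad\text{for all }j\text{ and }0\le s\le\min\{s_0,\sigma_j\}.
\end{equation}
Since $\sigma_1=\infty$ and $\alpha_1(1)\le\frac12-\eps$, we have $s_0<1$. Let $J:=\{j:\sigma_j>s_0\}$. Let $J'$ be the set of $j\in J$ for which $s-\beta_j(s)=s_0/2$ at some $s>s_0$. Choose $s_1\in(s_0,1)$ so close to $s_0$ that
\begin{itemize}
\item $s_1<\sigma_j$ for all $j\in J$;
\item no distance exponent lies in $\big(\frac{s_0}2,\ \frac{s_0}2+2(s_1-s_0)\big]$;
\item $s-\beta_j(s)=s_0/2$ on $[s_0,s_1]$ for all $j\in J'$.
\end{itemize}
We shall prove \eqref{ind} with $s_1$ in place of $s_0$, which is a contradiction.

\emph{Step 1: $\alpha_j(s)>s_0/2$ for $j\in J$ and $s\in(s_0,s_1]$.} Far along the sequence, every $l$ with $\tau_l(x_0)\le h^{s_0}$ has $\sigma_l\ge s_0$. By \eqref{ind}, Lemma \ref{transfer} applies to such $l$ with $t=h^{s_0}$ and $M=h^{-o(1)}$. Hence $\omega(h^{s_0})\le h^{s_0/2-o(1)}$. Since $d_{h^s}(y_j)\le\omega(h^s)$, Lemma \ref{loc} gives $\alpha_j(s)\ge s_0/2+\kappa(s-s_0)$.

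\emph{Step 2: if $j\in J\setminus J'$, then $\alpha_j=\beta_j=s/2$ on $[s_0,s_1]$.} Fix $s'\in(s_0,s_1)$. By Step 1 and the definition of $J'$, there is $\delta\in(0,s_1-s_0)$ such that
$$\alpha_j(s),\ \beta_j(s),\ s-\alpha_j(s),\ s-\beta_j(s)\in\big[\tfrac{s_0}2+\delta,\ \tfrac{s_0}2+s_1-s_0\big]\qquad\text{for }s\in[s',s_1].$$
These are the exponents of $d_t,r_t,t/d_t,t/r_t$ at $t=h^s$. Every distance exponent is at distance at least $\delta$ from this interval. Thus, far along the sequence, all $t\in[h^{s_1},h^{s'}]$ are $\eta$-clean for the pair $(x_j,y_j)$, with $\eta=h^{\delta/3}$.

Apply Proposition \ref{mono} with $t_0=h^{s'}$ and $t_1=h^s$, and divide by $|\log h|$. Since $|\beta_j(s')-s'/2|\le s'-s_0$ and $\hat\eta\to0$, we obtain
$$|\beta_j(s)-s/2|\le C\sqrt{s'-s_0}\qquad\text{for }s\in[s',s_1].$$
Letting $s'\to s_0$ gives $\beta_j(s)=s/2$. Then $\alpha_j(s)=s/2$ by \eqref{ab}.

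\emph{Step 3: $J'=\emptyset$.} Suppose not. Let $s'=\frac12(s_0+s_1)$, and consider $t\in[h^{s_1},h^{s'}]$. Far along the sequence, $\tau_l(x_0)\le t$ for $l\in J$ and $\tau_l(x_0)>6t$ for $l\notin J$. For $j\in J'$, the last inequality of \eqref{ab} gives $\alpha_j(s)\le\frac s2-\frac{s-s_0}{2(2n-1)}$ on $[s_0,s_1]$. So there is $\delta>0$ such that
\begin{equation}\label{long}
d_t(y_j)\ge h^{-\delta}\sqrt t\qquad\text{for all }j\in J',\ t\in[h^{s_1},h^{s'}].
\end{equation}

Given $t$, select $j\in J'$ for which $|K_t(y_j)|$ is largest. Let $z\in Z_t[v](y_j)$ and $K:=K_{3t}(y_j+z)$. By Lemma \ref{dual}$(b)$, $x_0\in K_t(y_j)\subset K$. By Lemma \ref{cover}, a.e.\ $x\in x_0+\mu(K-x_0)$ satisfies one of the following:
\begin{itemize}
\item $|x-x_0|\le2\sqrt{3t}$;
\item $Du(x)\in L^l_{6t}(x_0)$ for some $l\in J\setminus J'$;
\item $Du(x)\in L^l_{6t}(x_0)$ for some $l\in J'$.
\end{itemize}
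In the second case, \eqref{ind}, Step 2 and Lemma \ref{transfer} give $|x-x_0|\le h^{-o(1)}\sqrt t$, uniformly in $t$. By \eqref{long} and \eqref{G2}, the points in the first two cases therefore have measure at most $h^{\delta-o(1)}|K|$. By \eqref{mass} and Lemma \ref{vol}$(b)$, the points in the third case have measure at most
$$C\sum_{l\in J'}|L^l_{6t}(x_0)|\le C\sum_{l\in J'}|K_t(y_l)|\le C|K_t(y_j)| .$$
Hence $|K|\le C|K_t(y_j)|$, with $C$ independent of $h$. Lemma \ref{dual}$(c)$ gives
$$(1+c)Z_t[v](y_j)\subset Z_{7t}[v](y_j).$$

Use this at the heights $t=7^ih^{s_1}\le\frac17h^{s'}$, $i\ge0$. One index $j\in J'$ is selected for at least a fraction $1/N$ of them, and along a subsequence this index is fixed. Consequently
$$\diam Z_{h^{s_1}}[v](y_j)\le h^{c'}\diam Z_{h^{s'}}[v](y_j)$$
for some fixed $c'>0$. Since $\diam Z_t\approx t/r_t$, this says that $s_1-\beta_j(s_1)\ge s'-\beta_j(s')+c'$. But $s-\beta_j(s)$ is constant on $[s_0,s_1]$. This contradiction shows that $J'=\emptyset$.

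Steps 2 and 3 extend \eqref{ind} to $s_1$ for $j\in J$. For $j\notin J$ there is nothing to extend.
\end{proof}

We now translate Proposition \ref{round} into estimates for the potentials, renaming $\eps$ where needed. Let $x_0\in X_0$, $y\in Y$ and $\Phi(x_0,y)=0$. The bounds for $d_t$ and for $\diam Z_t\approx t/r_t$ give
\begin{align}
\Phi(x,y)&\ge c_\eps|x-x_0|^{2+\eps}&&\text{for }x\in X,\label{E1}\\
\Delta_zv(y)&\ge c_\eps|z|^{2+\eps}&&\text{for }|z|\le\diam Y.\label{E2}
\end{align}
If $x'\in\partial v(y')$, then $\Phi(x',y)\le(x'-x_0)\cdot(y'-y)$ by \eqref{I3}. So \eqref{E1} shows that $Dv(y)=x_0$ and
\begin{equation}\label{E3}
|x'-Dv(y)|\le C_\eps|y'-y|^{1-\eps}\qquad\text{for all }y'\in\R^n,\ x'\in\partial v(y').
\end{equation}
In the global case these estimates hold at every $y\in Y$.

\begin{proof}[Proof of the H\"older estimate in Theorem \ref{main1}]
We claim that $\Delta_\xi u(x)\ge c_\eps|\xi|^{2+\eps}$ whenever $x\pm\xi\in X$. For a.e.\ $x\in\Om\cap U$ this follows from \eqref{E1} and \eqref{I2}. For $x\notin U$ we have $\Delta_\xi u(x)\ge|\xi|^2$. The claim follows by continuity.

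Now let $y,y'\in\R^n$, $x\in\partial v(y)$ and $x'\in\partial v(y')$. By \eqref{I2} and \eqref{I3},
\begin{equation}\label{hold}
c_\eps|x-x'|^{2+\eps}\le\Delta_{\frac{x-x'}2}u\big(\tfrac{x+x'}2\big)\le\Phi(x',y)\le(x-x')\cdot(y-y').
\end{equation}
Hence $Dv\in C^{1-\eps}(\R^n)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}$(i)$]
We have $u_j\le u$ on $X$. At a.e.\ $x\in\Om$, either $u(x)=u_0(x)$, or $Du(x)\in Y_j$ for some $j$ and then $u(x)=u_j(x)$. So $u=\max_ju_j$ on $\bom$. For $j\ge1$, \eqref{E2} holds at the midpoint of any two points of $Y_j$. The argument of \eqref{hold}, with the roles of $x$ and $y$ exchanged, gives $Du_j\in C^{1-\eps}(\R^n)$.

Where $u$ is not differentiable, the maximum is attained by two functions with different gradients. At a free boundary point $x\in\Om$ it is attained by $u_0$ and by some $u_j$ with $j\ge1$, and $Du_0(x)=x\notin Y$ while $Du_j(x)\in Y$. The implicit function theorem completes the proof.
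\end{proof}

\section{$W^{2,p}$ estimate}\label{S6}

We use Caffarelli's interior estimate \cite{C90} in the following form. For each $p<\infty$ there is $\eta_p>0$ with this property: if $B_1\subset S\subset B_n$ is convex, and $w$ is an Alexandrov solution with $|\det D^2w-1|\le\eta_p$ in $S$ and $w=0$ on $\partial S$, then
$$\|D^2w\|_{L^p(\{w\le\frac12\min w\})}\le C(n,p).$$
In particular, strictly convex solutions with continuous positive right-hand side are in $W^{2,p}_{loc}$. The covering argument below follows Savin \cite{Sa}.

\begin{proof}[Completion of the proof of Theorem \ref{main1}]
For a Borel set $E\subset\Om^*$, the set $Dv(E)$ agrees up to a null set with $\{x\in\Om\cap U:Du(x)\in E\}$. Hence $\det D^2v=g/f(Dv)$ in $\Om^*$ in the sense of Alexandrov. Let $\Gamma_X=\bigcup_i\partial X_i$ and $\Gamma_Y=\bigcup_l\partial Y_l$, and for $y\in Y$ put
$$\varrho(y):=\min\{\dist(y,\Gamma_Y),\ \dist(Dv(y),\Gamma_X)\}.$$
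By \eqref{mass} and the convexity of the bodies,
\begin{equation}\label{layer}
|\{y\in Y:\varrho(y)\le\delta\}|\le C\delta .
\end{equation}

Let $\delta\le\delta_0$ with $\delta_0=\delta_0(p,\eps)$ small, and let $y\in Y$ with $\varrho(y)\ge\delta$. Put $S=\{y':\Phi(Dv(y),y')<\delta^4\}$. By \eqref{E3}, and by \eqref{E2} at the midpoints $\frac12(y+y')$ with $y'\in B_\delta(y)\subset Y$,
$$B_{2\delta^{2+\eps}}(y)\subset S\subset B_{\delta^{2-\eps}}(y),\qquad Dv(S)\subset B_\delta(Dv(y)).$$
So $S$ avoids $\Gamma_Y$ and $Dv(S)$ avoids $\Gamma_X$. The oscillation of $g/f(Dv)$ in $S$ is therefore at most $C\varpi(\delta)$. Normalising $S$ and applying Caffarelli's estimate, we get
$$\int_B|D^2v|^p\le C\delta^{-\eps(4p+2n)}|B|,\qquad B=B_{\delta^{2+\eps}}(y).$$
Cover $\{\delta\le\varrho<2\delta\}$ by such balls with bounded overlap. They lie in $\{\varrho\le3\delta\}$. Taking $\eps(4p+2n)=\frac12$ and using \eqref{layer}, we find
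$$\int_{\{\delta\le\varrho<2\delta\}}|D^2v|^p\le C\delta^{1/2}.$$
Sum over dyadic $\delta$, and cover $\{\varrho\ge\delta_0\}$ by the balls with $\delta=\delta_0$. This gives $v\in W^{2,p}(\{\varrho>0\})$.

It remains to check that the measure $D^2v$ does not charge $\{\varrho=0\}$. By \eqref{E3} and convexity, $|D^2v|(B_r(y))\le Cr^{n-\eps}$ for $y\in Y$. If $\varrho(y)=0$, then $\varrho\le Cr^{1-\eps}$ on $Y\cap B_r(y)$, a set of measure at least $cr^n$. By \eqref{layer}, $\{\varrho=0\}$ can thus be covered by $Cr^{1-\eps-n}$ balls of radius $r$ centred on it. Its $|D^2v|$-measure is at most $Cr^{1-2\eps}$, which tends to $0$ with $r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}$(ii)$]
Let $\varrho(y)>0$. The convex set $\{y':\Phi(Dv(y),y')=0\}$ equals $\{y\}$, since by \eqref{E2} it contains no segment with midpoint in $Y$. So $Dv$ is a homeomorphism from the open set $\{\varrho>0\}$ onto an open set $G\subset\Om$, with inverse $Du$. In $G$, $u$ is a strictly convex Alexandrov solution with continuous positive right-hand side, so $u\in W^{2,p}_{loc}(G)$. Also $|D^2u|=|(D^2v)^{-1}(Du)|\le C|D^2v(Du)|^{n-1}$ a.e.\ in $G$. Hence $D^2u\in L^p(G)$ by Theorem \ref{main1} and \eqref{mass}. On the open set $\Om\setminus Dv(Y)$ we have $u=u_0$.

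The rest of $\Om$ lies in $\Sigma:=\Gamma_X\cup Dv(\Gamma_Y)$, which has Hausdorff dimension at most $n-1$ by \eqref{E3}. If $u$ is differentiable at $x$, then $(i)$ and convexity give
$$\limsup_{r\to0}r^{\frac12-n}|D^2u|(B_r(x))\le C.$$
Since $\mathcal H^{n-1/2}(\Sigma)=0$, the set of such points of $\Sigma$ is null for $|D^2u|$. So the singular part of $D^2u$ is concentrated on the non-differentiability set. That set lies in finitely many $C^1$ hypersurfaces, and therefore carries no Cantor part.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}$(iii)$]
The maps $Dv$ and $Du_j$ are inverse homeomorphisms between $Y_j$ and $X\cap\{u_j=u\}$. Let $x_0$ be a point of the latter set, and let $y=Du_j(x_0)$. Let $\mathcal A$ consist of the vectors $Du_l(x_0)-y$ with $l\ne j$ and $u_l(x_0)=u(x_0)$, together with all outer unit normals of $X$ at $x_0$. Then $\mathcal A$ is compact, $0\notin\mathcal A$, and $\Phi(x_0,y+z)=0$ for all $z$ in the convex hull of $\mathcal A\cup\{0\}$.

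Suppose that $0=\sum_i\theta_iz_i$ is a convex combination of points of $\mathcal A$ with $\theta_1>0$. Then $\Phi(x_0,y\pm\theta_1z_1)=0$, which contradicts \eqref{E2}. So there is a unit vector $e$ with $e\cdot z<0$ for all $z\in\mathcal A$.

Near $x_0$, each of the sets $\Om$ and $\{u_j>u_l\}$ is therefore either a full neighbourhood or the strict epigraph of a Lipschitz function in the direction $e$. The same is true of their intersection $U_j$, and $\overline{U_j}=X\cap\{u_j=u\}$. Since this closure is connected, $U_j$ is a Lipschitz domain. As $u$ is $C^1$ in $U_j$, the regularity of the two maps follows from $(i)$, $(ii)$ and Theorem \ref{main1}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
By \eqref{E3}, the compact set $\partial u(\bar x)\cap Y$ has a neighbourhood $\mathcal N'$ with $\partial v(\mathcal N')\subset X_0$. Hence \eqref{E1}--\eqref{E3} hold at every $y\in Y\cap\mathcal N'$. Let $\mathcal N\Subset\mathcal N'$ be a smaller neighbourhood. By upper semicontinuity, for $x$ near $\bar x$ we have $\partial u(x)\cap Y\subset\mathcal N$, and $\partial u_j(x)\subset\mathcal N$ for every $j\ge1$ with $u_j(\bar x)=u(\bar x)$. The proofs of the $W^{2,p}$ estimate and of Theorem \ref{main2}$(i),(ii)$ now apply with the base points $y$ restricted to $Y\cap\mathcal N$.
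\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
A strictly convex solution whose right-hand side lies between two positive constants is $C^1$ \cite{C91}. Let $B$ be a small closed ball with centre $\bar y$. Then $g\chi_B$ is admissible, and $u(x)=\max_{y\in B}\{x\cdot y-w(y)\}$ satisfies $(Du)_\sharp\chi_{Dw(B)}=g\chi_B$. The point $\bar x=Dw(\bar y)$ is interior to $Dw(B)$, and $v=w$ on $B$. Theorem \ref{main3} gives $w\in W^{2,p}$ near $\bar y$.
\end{proof}

\section{Counter examples}\label{S7}

The following known examples mark the limits of Theorem \ref{main1}.

First, a finite union of convex bodies cannot be replaced by a smooth domain. Let $\Om=B_1$ and $\Om^*=\{1<|y|<2^{1/n}\}$, with unit densities. Then
$$Dv(y)=(|y|^n-1)^{1/n}\frac y{|y|}\qquad\text{in }\Om^*.$$
So $Dv\notin C^\alpha(\overline{\Om^*})$ for $\alpha>\frac1n$, and $v\notin W^{2,p}(\Om^*)$ for $p\ge\frac n{n-1}$. The annulus can be exhausted in measure by finite unions of balls of one fixed radius. By the stability of optimal transport, the constants in Theorem \ref{main1} must therefore depend on the number of bodies.

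Second, $\Om$ must be convex for $Dv$ to be continuous in general. If $\Om^*=B_1$ and $\Om$ consists of its two halves $B_1\cap\{\pm x_1>0\}$ shifted by $\pm e_1$, then $v=\frac12|y|^2+|y_1|$ in $\Om^*$ up to a constant; compare \cite{C92}.

Third, admissible densities cannot be replaced by bounded measurable ones. For each $p>1$, Wang \cite{W} constructed a strictly convex solution that is not in $W^{2,p}_{loc}$, although its right-hand side lies between two positive constants.

Finally, the endpoint $\eps=0$, $p=\infty$ is false. By \cite[Section 7]{CLW}, the solution of \eqref{mao} for two suitable discs with unit densities is not $C^{1,1}$ in the closed active region. Since $\det D^2u=1$ there, $D^2v$ is unbounded as well.

\end{document}
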